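\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\e}{\epsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\pa}{\partial}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tL}{\mathtt{L}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{ass}[lem]{Assumption}
\numberwithin{equation}{section}

\title{\bf Modulational instability of standing and quasi-periodic\\ gravity waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that small standing gravity waves in deep water are linearly unstable under longitudinal long-wave perturbations. At amplitude $\e$ and Floquet exponent $\mu\sim\e$, $\mu<\sqrt2\,\e$, the growth rate is $\frac\mu8\sqrt{2\e^2-\mu^2}+o(\e^2)$. More generally, we compute to leading order the top Lyapunov exponent of any small smooth solution whose Fourier amplitudes stay almost constant. This covers time quasi-periodic traveling waves. The linearized equations are not autonomous, and the relevant Floquet multipliers are not isolated. Using an almost conserved wave action in place of a spectral gap, we reduce the problem to explicit $2\times2$ Hamiltonian and reversible matrices.
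\end{abstract}

\tableofcontents

\section{Introduction and main result}

Standing waves are solutions of the gravity water waves equations which are even in space and periodic in space and time. Rayleigh \cite{Ray} expanded them to third order in 1915. Because of small divisors, their existence was proved only much later, by Plotnikov-Toland \cite{PT} in finite depth and by Iooss-Plotnikov-Toland \cite{IPT} in deep water, see also \cite{IP}. Time quasi-periodic waves were then constructed by Baldi-Berti-Haus-Montalto \cite{BBHM} in finite depth and by Feola-Giuliani \cite{FG} in deep water. These quasi-periodic waves are linearly stable under perturbations with the same spatial period.

Longer perturbations are expected to destabilize them. For standing waves this was predicted from model equations by Okamura \cite{Ok} and Pierce-Knobloch \cite{PK}, and from a formal modulation theory by Bridges and Laine-Pearson \cite{BL}. It was observed numerically by Mercer-Roberts \cite{MR}; see \cite{Wi} for computations with co-periodic perturbations.

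The rigorous theory concerns \emph{steady} waves. The Benjamin-Feir instability \cite{BF} of small Stokes waves was proved by Bridges-Mielke \cite{BrM} and Nguyen-Strauss \cite{NS}, and its spectrum in deep water was described by Berti-Maspero-Ventura \cite{BMV1}. A nonlinear result is due to Chen-Su \cite{ChS}. High-frequency instabilities were obtained in \cite{HY,BMV,BCMV} and three-dimensional ones in \cite{BMR}. Rodrigues-Sun-Yang \cite{RSY} recently proved generic instability at arbitrary amplitude in finite depth, and Cadiot-Haziot \cite{CH} treated a branch of large waves with constant vorticity. All these works study the spectrum of a time-independent operator. To our knowledge, longitudinal instability had not been proved for standing waves or for quasi-periodic waves of the full equations.

This paper proves it in deep water. The equations \eqref{WW} and their linearization \eqref{lin} are recalled below.

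\begin{teo}\label{thm:standing}
Let $(\eta_\e,\psi_\e)$, with $\e$ in a set accumulating at $0$, be solutions of \eqref{WW} which are $2\pi$-periodic in $x$, periodic in $t$, of size $O(\e)$ in $H^{14}_x$, and satisfy, uniformly in $(t,x)$,
$$
\eta_\e=\e\cos x\cos\omega_\e t+o(\e),\qquad \psi_\e=-\e\cos x\sin\omega_\e t+o(\e).
$$
Let $\mu=m\e+o(\e)$ with $0<m<\sqrt2$. For $\e$ small, the linearized equations have a nonzero solution $e^{\lambda t}e^{\im\mu x}\phi(t,x)$, where $\phi$ has the same periods as the wave and
\begin{equation}\label{rate}
\Re\lambda=\e^2\Big(\frac m8\sqrt{2-m^2}+o(1)\Big).
\end{equation}
No solution with Floquet exponent $\mu$ has a larger exponential growth rate. If $m\ge\sqrt2$, every such growth rate is at most $o(\e^2)$.
\end{teo}

Some comments are in order.

\smallskip
1. Families of this form are constructed in \cite{IPT}, for $\e$ in a set of density one at $0$. One can take $\mu=1/q$ with $q$ an integer close to $1/(m\e)$. Hence the wave is unstable under $2\pi q$-periodic perturbations. The largest rate in \eqref{rate} is $\e^2/8$, at $m=1$.

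\smallskip
2. Formula \eqref{rate} is the Benjamin-Feir rate of either of the two progressive waves of amplitude $\e/2$ which compose the standing wave.

\smallskip
3. Theorem \ref{thm:standing} is deduced from Theorem \ref{thm:main}, which requires no periodicity in time and no Diophantine condition, and allows infinitely many excited modes. That theorem shows that the multimodal standing waves of \cite{IP} and the quasi-periodic waves of \cite{FG} are exponentially unstable too. For a single mode it gives back the leading-order rate of \cite{BMV1}.

\smallskip
4. The results are linear and concern deep water. We make no claim about nonlinear instability or finite depth.

\smallskip
We now outline the proof. Its finite-dimensional part resembles that of \cite{BMV}. Near a collision of two modes of opposite Krein signature, one reduces to a matrix $\left(\begin{smallmatrix}-\im\alpha&\beta\\ \beta&\im\gamma\end{smallmatrix}\right)$, which is unstable exactly when $4\beta^2>(\alpha+\gamma)^2$. Its entries are computed by listing the chains of harmonics that join the two modes.

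In \cite{BMV} the reduction uses Kato's projector around an isolated eigenvalue. No such projector exists here. The unperturbed multipliers $e^{\pm2\pi\im\sqrt{|j+\mu|}}$, $j\in\bZ$, are dense in the unit circle, with both signatures. We must therefore show that infinitely many modes, coupled by an unbounded operator, do not interfere with a growth of size $\e^2$. The cubic energy estimates of \cite{Wu,HIT} give rates $O(\e^2)$, which is not enough, and approximation by envelope equations \cite{TW} covers only times $O(\e^{-2})$.

We use three ingredients.
\begin{itemize}
\item In Wu's coordinates \cite{Wu} the only term of order $\e$ is smoothing. We remove it and construct a \emph{wave action} whose time derivative is $\e^2$ times a compact form.
\item For $\mu\sim\e$, modes with different group velocities are detuned by $\e\gg\e^2$. Averaging in the manner of \cite{Sc} leaves one $2\times2$ matrix for each wavenumber.
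\item An invariant cone extends the resulting growth from times $O(\e^{-2})$ to all times.
\end{itemize}

\noindent{\bf The water waves equations.}
We consider a two-dimensional irrotational fluid in $\{y<\eta(t,x)\}$, with unit gravity and velocity potential $\Phi$. If $\psi$ is the trace of $\Phi$ and $G(\eta)$ is the Dirichlet-Neumann operator, then
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\frac{\psi_x^2}2+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}.
\end{equation}
Our waves are $2\pi$-periodic in $x$, $\eta$ has zero mean, and $\psi$ is defined up to a constant.

\smallskip
\noindent$\bullet$ {\bf Notation.} We write $f_n$ or $(f)_n$ for the coefficient of $e^{\im nx}$ in $f$. We set $\langle k\rangle:=1+|k|$, $\Omega_k:=\sqrt{|k|}$ and $\Omega'_k:=\sgn(k)/(2\Omega_k)$.

\smallskip
The complex amplitudes $A_j:=\eta_j+\im\Omega_j\psi_j$, $j\ne0$, satisfy $\eta=\sum_j\Re(A_je^{\im jx})$. For linear waves $\dot A_j=-\im\Omega_jA_j$.

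\begin{ass}\label{H}
For $\e$ in a set accumulating at $0$, we are given a solution of \eqref{WW} on $I_\e=[0,T_\e)$, $T_\e\le\infty$, such that
\begin{itemize}
\item[{\rm(H1)}] $\|\eta(t)\|_{H^{14}}+\|\psi_x(t)\|_{H^{13}}\le K\e$ on $I_\e$, with $K$ independent of $\e$;
\item[{\rm(H2)}] for each $j\neq0$ there is $\rho_j\ge0$ with $\sup_{t\in I_\e}\big|\e^{-1}|A_j(t)|-\rho_j\big|\to0$ as $\e\to0$.
\end{itemize}
The Floquet exponent is $\mu=m\e+o(\e)$, with $m>0$ fixed.
\end{ass}

\noindent{\bf Linearization.}
In the good unknown $(\zeta,\varphi):=(\delta\eta,\delta\psi-\Phi_y\delta\eta)$ the linearized equations are, cfr. \cite{La},
\begin{equation}\label{lin}
\zeta_t+\pa_x(\Phi_x\zeta)=G(\eta)\varphi,\qquad \varphi_t+\Phi_x\varphi_x+\mathfrak p\,\zeta=0.
\end{equation}
Here $\Phi_x,\Phi_y$ are evaluated on the surface and $\mathfrak p:=1+(\pa_t+\Phi_x\pa_x)\Phi_y$. We consider \eqref{lin} on functions with Fourier modes $k\in\bZ+\mu$, with the norm
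$$
\|(\zeta,\varphi)\|^2:=\sum_k\big(\Omega_k^{-1}|\zeta_k|^2+\Omega_k|\varphi_k|^2\big).
$$

\begin{teo}\label{thm:main}
Under Assumption \ref{H}, set
\begin{equation}\label{gamma}
\gamma:=\max_{j\ne0}\gamma_j,\qquad \gamma_j:=\frac{m}{8|j|^{3/2}}\sqrt{\big(8j^4\rho_j^2-m^2\big)_+}\,.
\end{equation}
For any $\delta>0$ there are $C,\e_0>0$ such that the following holds for $\e<\e_0$. Every solution of \eqref{lin} with datum of norm one satisfies
$$
\|(\zeta,\varphi)(t)\|\le Ce^{(\gamma+\delta)\e^2t},\qquad t\in I_\e.
$$
If $\gamma>0$, one of these solutions satisfies
$$
\|(\zeta,\varphi)(t)\|\ge C^{-1}e^{(\gamma-\delta)\e^2t},\qquad t\in I_\e.
$$
\end{teo}

If some $\rho_j$ is nonzero, then $\gamma>0$ for small $m$.

\smallskip
\noindent{\bf The reduced matrices.}
For $j\neq0$ let
\begin{equation}\label{Lj}
\tL_j:=\begin{pmatrix}-\im(\beta_j-\kappa_j)&\beta_j\\ \beta_j&\im(\beta_j-\kappa_j)\end{pmatrix},\qquad
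\beta_j:=\tfrac12|j|^{5/2}\rho_j^2,\qquad \kappa_j:=\frac{m^2}{8|j|^{3/2}}.
\end{equation}
We use sequences $h=(h_k^\sigma)$, $k\in\bZ+\mu$, $\sigma=\pm$, in the spaces $\ell^2_r$ with norms $\|h\|_r^2:=\sum\langle k\rangle^{2r}|h^\sigma_k|^2$, and $\|h\|:=\|h\|_0$. Let $\Sigma$ be multiplication by $\sigma$, and let $\Pi_N$ be the projector on $|k|<N+\frac12$. On the range of $\Pi_N$ we define $\tL$ to be $0$ on $h_\mu^\pm$ and $\tL_j$ on each pair $(h^+_{j+\mu},h^-_{-j+\mu})$. We call this pair the $j$-th \emph{block}.

\begin{teo}\label{thm:red}
Under Assumption \ref{H} there is a linear isomorphism $(\zeta,\varphi)\mapsto h\in\ell^2$, uniformly bounded together with its inverse, in which the propagator $U(t,t_0)$ of \eqref{lin} has the following properties for $\e$ small.
\begin{itemize}
\item[(i)] $U^*\Sigma U=\Sigma$.
\item[(ii)] There are Hermitian forms $E_t$ with $E_t(h)=(1+O(\e))\|h\|^2$ such that, along solutions,
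$$\Big|\frac d{dt}E_t(h(t))\Big|\le C_0\e^2\|h(t)\|_{-1/4}^2.$$
The isomorphism and $E_t$ depend on $t$ only through the wave at time $t$.
\item[(iii)] For any $N$ there are diagonal unitary operators $\Theta(t)$ such that $\widehat U:=\Theta(t)^{-1}U(t,t_0)\Theta(t_0)$ satisfies, for any fixed $\tau>0$,
$$
\sup_{|t-t_0|\le\tau\e^{-2}}\big\|\Pi_N\widehat U-e^{\e^2(t-t_0)\tL}\Pi_N\big\|\to0\quad\text{as }\e\to0.
$$
\end{itemize}
\end{teo}

Section \ref{sec:crit} deduces Theorems \ref{thm:standing} and \ref{thm:main} from Theorem \ref{thm:red}, which is proved in Sections \ref{sec:exp}--\ref{sec:res}.

\section{Instability without separated eigenvalues}\label{sec:crit}

Here $o(1)$ refers to $\e\to0$ with $N,\tau$ fixed, and is uniform in time. By (ii) and Gronwall's lemma,
\begin{equation}\label{rough}
\|U(t,t_0)\|\le2e^{C_0\e^2|t-t_0|}.
\end{equation}
We write $\Pi:=\Pi_N$ and $\Pi^\perp:=1-\Pi$.

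\begin{lem}\label{lem:split}
For $0\le t-t_0\le\tau\e^{-2}$ we have, in operator norm,
$$
\widehat U=e^{\e^2(t-t_0)\tL}\Pi+\Pi^\perp\widehat U\Pi^\perp+o(1),\qquad \|\Pi^\perp\widehat U\Pi^\perp\|\le e^{C_0\tau/\sqrt N}+o(1).
$$
\end{lem}

\begin{proof}
By (iii), both $\Pi U(t,t_0)\Pi^\perp$ and $\Pi U(t_0,t)\Pi^\perp$ are $o(1)$. By (i), $U(t,t_0)^*=\Sigma U(t_0,t)\Sigma$. Hence $\Pi^\perp U(t,t_0)\Pi=o(1)$ too, and the first formula follows.

If $h(t_0)$ is a unit vector in the range of $\Pi^\perp$, then $\Pi h(t)=o(1)$. So $\|h(t)\|^2_{-1/4}\le N^{-1/2}\|h(t)\|^2+o(1)$, and (ii) gives $\dot E\le2C_0\e^2N^{-1/2}E+o(\e^2)$. Integration yields the second formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The matrix $\tL_j$ is traceless, and
$$
-\det\tL_j=\kappa_j(2\beta_j-\kappa_j)=\frac{m^2}{64|j|^3}\big(8j^4\rho_j^2-m^2\big).
$$
Its eigenvalues are $\pm\gamma_j$ if $\gamma_j>0$, and lie on the imaginary axis otherwise. By (H1), $j^2\rho_j\to0$, so only finitely many $\gamma_j$ are positive. Fix $N$ larger than the moduli of their indices and such that $C_0/\sqrt N<\delta/2$.

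{\bf (Upper bound).} For $\tau$ large, $\|e^{\tau\tL}\|\le e^{(\gamma+\delta/2)\tau}$. Put $t_n:=n\tau\e^{-2}$. By Lemma \ref{lem:split}, $\|U(t_{n+1},t_n)\|\le e^{(\gamma+\delta)\tau}$ for $\e$ small. We iterate and use \eqref{rough} on the last interval.

{\bf (Lower bound).} Let $\gamma>0$. The eigenvalue $\gamma$ of $\tL$ is semisimple. The other eigenvalues have real part at most some $\gamma'\in[0,\gamma)$, independent of $N$. We may assume $\delta<\gamma-\gamma'$.

Split $\Theta(t_n)^{-1}h(t_n)=h_n^u+h_n^c$. Here $h_n^u$ lies in the eigenspace of $\gamma$, and $h_n^c$ lies in the sum of the other spectral subspaces of $\tL$ and the range of $\Pi^\perp$. For $\tau$ large, Lemma \ref{lem:split} gives
\begin{align*}
\|h^u_{n+1}-e^{\gamma\tau}h^u_n\|&\le o(1)\big(\|h_n^u\|+\|h_n^c\|\big),\\
\|h^c_{n+1}\|&\le e^{(\gamma'+\delta)\tau}\|h^c_n\|+o(1)\big(\|h_n^u\|+\|h_n^c\|\big).
\end{align*}
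Thus, for $\e$ small, the cone $\|h^c\|\le\|h^u\|$ is invariant, and in it $\|h^u_{n+1}\|\ge e^{(\gamma-\delta)\tau}\|h_n^u\|$. We choose a datum with $h_0^c=0$. Between the times $t_n$ we apply \eqref{rough} backwards.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:standing}]
Assumption \ref{H} holds with $T_\e=\infty$, $\rho_{\pm1}=\frac12$ and all other $\rho_j=0$. Hence $\gamma=\frac m8\sqrt{(2-m^2)_+}$, and Theorem \ref{thm:main} gives the last assertion.

Let $m<\sqrt2$, let $T$ be the time period and $\mathcal M:=U(T,0)$. By Theorem \ref{thm:main}, the spectral radius of $\mathcal M$ is $e^{(\gamma+o(1))\e^2T}>1$. Since $E_T=E_0$, property (ii) gives
$$
E_0(\mathcal Mh)\le E_0(h)+C_0\e^2\int_0^T\|U(t,0)h\|^2_{-1/4}\,dt.
$$
By dominated convergence, the integral tends to zero along weakly null sequences. So the essential norm of $\mathcal M$, in the Hilbert norm defined by $E_0$, is at most $1$. The spectral radius is therefore attained at an eigenvalue $e^{\lambda T}$, and an eigenvector gives the required solution.
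\end{proof}

\section{Taylor expansion of the linearized operator}\label{sec:exp}

In this section $O(\e^n)$, for a periodic function, refers to the $H^{10}$ norm.

\smallskip
\noindent{\bf Change of variables.}
Let $Z=u+W(t,u)$ be the boundary value of the conformal map from the lower half-plane onto the fluid, normalized by $\Re W_0=0$. Let $V:=(\Phi_x-\im\Phi_y)\circ Z$. Then $W$ has only nonpositive Fourier modes and $V$ only negative ones. By (H1) and the regularity of conformal maps, $\|W\|_{H^{14}}+\|V\|_{H^{13}}\le C\e$. The two boundary conditions read
\begin{equation}\label{conf}
(\pa_t+\mathfrak b\pa_u)Z=\bar V,\qquad(\pa_t+\mathfrak b\pa_u)V=\im-\im\mathfrak a\bar Z_u,
\end{equation}
with real $\mathfrak a,\mathfrak b$, and $\mathfrak p=\mathfrak a\Re Z_u$.

Following \cite{Wu}, we use the coordinate $\alpha:=u+2\Re W$, and we write its inverse as $u=\alpha-\xi(t,\alpha)$. Regarding $x=\Re Z$ as a function of $(t,\alpha)$, we set $f:=x_\alpha\zeta$ and $g:=\varphi$. This change is uniformly bounded, with its inverse, in our norm. For $g$ this follows by interpolation between $L^2$ and $\dot H^1$, and for $f$ by duality.

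By conformal invariance $G(\eta)=x_u^{-1}|D_u|$. Hence \eqref{lin} becomes
\begin{equation}\label{sys}
f_t+\pa_\alpha(bf)=\cG g,\qquad g_t+bg_\alpha+(1+a)f=0,
\end{equation}
where
$$
b:=2\Re V-\mathfrak b,\qquad1+a:=\mathfrak a\,\alpha_u,\qquad\cG:=\cC^*|D|\cC,\qquad(\cC g)(u):=g(\alpha(u)).
$$
Let $w$ be the part with negative modes of $W$, regarded as a function of $\alpha$, and let $v:=-w_t$. We define amplitudes $c_l(t)$, $l\neq0$, by
\begin{equation}\label{wv}
w=\sum_{n\ge1}(c_{-n}+\bar c_n)e^{-\im n\alpha},\qquad v=\sum_{n\ge1}\im\Omega_n(c_{-n}-\bar c_n)e^{-\im n\alpha}.
\end{equation}

\begin{lem}\label{lem:coef}
The functions $a,b$ and their first two time derivatives are $O(\e^2)$. Moreover
$$
a=a^{(2)}+O(\e^3),\qquad b=b^{(2)}+O(\e^3),\qquad \xi=\xi^{(1)}+\xi^{(2)}+O(\e^3),
$$
where $\xi^{(1)}:=w+\bar w$. The real functions $a^{(2)},b^{(2)},\xi^{(2)}$ are determined by
\begin{equation}\label{quad}
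a^{(2)}_n=(\im\bar vv_\alpha-|w_\alpha|^2)_n,\qquad b^{(2)}_n=(\bar vw_\alpha)_n,\qquad\xi^{(2)}_n=-(\bar ww_\alpha)_n
\end{equation}
for $n>0$, and by the real parts of these expressions for $n=0$. Finally,
\begin{equation}\label{cl}
|c_l|\le C\e|l|^{-13},\qquad|\dot c_l+\im\Omega_lc_l|\le C\e^3|l|^{-10},\qquad c_l=-\im\sgn(l)A_l+O(\e^2).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{conf}, $\mathfrak b=\bar V/Z_u-W_t/Z_u$. The last quotient has no positive modes and has purely imaginary mean. So, in the variable $u$, we have $b_n=(\bar VW_u/Z_u)_n$ for $n>0$, and the real part of this for $n=0$.

Multiplying the second equation in \eqref{conf} by $\im Z_u$ gives
$$
\mathfrak a|Z_u|^2=1+\im\bar VV_u+\big(W_u+\im Z_uV_t-\im W_tV_u\big).
$$
The bracket has only negative modes, so $(\mathfrak a|Z_u|^2-1)_n=(\im\bar VV_u)_n$ for $n\ge0$. Since $\alpha_u=|Z_u|^2-|W_u|^2$, we have $1+a=\mathfrak a|Z_u|^2(1-|W_u/Z_u|^2)$. Thus $a,b$ are of size $\e^2$ in $H^{12}$. By \eqref{conf}, each time derivative costs at most one space derivative.

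Let $\mathsf W,\mathsf V$ denote $W,V$ as functions of $\alpha$, so that $\xi=2\Re\mathsf W$. The function $W=\mathsf W+\xi\mathsf W_\alpha+O(\e^3)$ has no positive modes and has imaginary mean. This gives the expansion of $\xi$.

Since $\bar Z=\alpha-\mathsf W$, the equations \eqref{conf} become
\begin{equation}\label{WV}
\mathsf W_t=-\mathsf V+b-b\mathsf W_\alpha,\qquad\mathsf V_t=\im\mathsf W_\alpha-\im a+\im a\mathsf W_\alpha-b\mathsf V_\alpha.
\end{equation}
Hence $W=w+O(\e^2)$ and $V=v+O(\e^2)$, which proves the first two formulas in \eqref{quad}.

By \eqref{WV}, $\mathsf W_{tt}+\im\mathsf W_\alpha=b_t+\im a+O(\e^3)$. On negative modes and up to $O(\e^3)$, we have $b=v\bar w_\alpha$, and therefore
$$
b_t=\im|w_\alpha|^2-v\bar v_\alpha,\qquad \im a=v\bar v_\alpha-\im|w_\alpha|^2.
$$
These terms cancel, so $w_{tt}+\im w_\alpha=O(\e^3)$. This is the second estimate in \eqref{cl}. The first holds because $w,v$ are of size $\e$ in $H^{13}$. The third follows from $\eta=\Im w+O(\e^2)$ and $|D|\psi=-\Im v+O(\e^2)$.
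\end{proof}

\noindent{\bf The operator $\cG$.}
We write $\cG_{kk'}$ for the coefficient of $e^{\im k\alpha}$ in $\cG e^{\im k'\alpha}$.

\begin{lem}\label{lem:G}
We have $(\cG-|D|)_{kk'}=\cG^{(1)}_{kk'}[\xi]+\cG^{(2)}_{kk'}[\xi]+\cG^{(3)}_{kk'}$, where the $n$-th term is bounded by $C\e^n|kk'|\langle|k|+|k'|\rangle^{-8}$. For $k>0$,
\begin{equation}\label{G12}
\begin{aligned}
\cG^{(1)}_{kk'}[\xi]&=2\im kk'\,\xi_{k-k'}\mathbf 1_{k'<0},\\
\cG^{(2)}_{kk'}[\xi]&=kk'^2(\xi^2)_{k-k'}\mathbf 1_{k'<0}+2kk'\sum_{p\in\bZ+k,\ p<0}|p|\,\xi_{k-p}\xi_{p-k'}.
\end{aligned}
\end{equation}
For $k<0$ one takes the complex conjugates of these formulas at $(-k,-k')$.
\end{lem}

\begin{proof}
An integration by parts gives
$$
\cC_{pk}=\frac kp(e^{\im p\xi})_{p-k}=\delta_{pk}+\im k\int_0^1(\xi e^{\im sp\xi})_{p-k}\,ds.
$$
The Taylor expansion of $\cC_{pk}-\delta_{pk}$ starts with $\im k\xi_{p-k}-\frac12kp(\xi^2)_{p-k}$. After subtracting $n=0,1,2$ of these terms, the remainder is at most $C\e^{n+1}|k||p|^n$.

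If $pk<0$ or $|k|\ge2|p|$, the phase $(k-p)\alpha+sp\xi$ has derivative of modulus at least $|k-p|/2$. Since $\xi\in C^{13}$, integration by parts then improves these bounds by a factor $\langle k-p\rangle^{-12}$.

A change of variables shows that $\cC^*D\cC=D$. Subtracting $\sgn(k)$ times this identity from $\cG=\cC^*|D|\cC$, we obtain
$$
(\cG-|D|)_{kk'}=2\sum_{p:\ pk<0}|p|\,\overline{\cC_{pk}}\,\cC_{pk'}.
$$
Inserting the expansion of $\cC$ gives \eqref{G12}. The factor $\cC_{pk}$ decays in $|p|+|k|$, and $\cC_{pk'}$ decays in $|k'|$ when $|k'|\ge2|p|$. Summing over $p$ gives the bounds.
\end{proof}

\noindent{\bf The phases of the wave.}
We use the following result of Dyachenko-Zakharov \cite{DZ} and Craig-Worfolk \cite{CW}, see also \cite{BFP}. In the canonical coordinates $z_j:=\sqrt{\pi/\Omega_j}\,A_j$, with $J_j:=|z_j|^2$, the Birkhoff normal form of \eqref{WW} up to degree four is
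\begin{equation}\label{BNF}
\sum_j\Omega_jJ_j+\frac1{2\pi}\sum_{j,l}jl\min(|j|,|l|)J_jJ_l-\frac1{4\pi}\sum_j|j|^3J_j^2.
\end{equation}
We also need the elementary bound, valid for all choices of signs,
\begin{equation}\label{div}
\big|\sqrt{x+y}\pm\sqrt x\pm\sqrt y\big|\ge\tfrac12\min(\sqrt x,\sqrt y),\qquad x,y>0.
\end{equation}
Set
\begin{equation}\label{Sj}
S_j:=j\sum_{l\neq0}\sgn(l)\,\Omega_l\min(|j|,|l|)\,\rho_l^2.
\end{equation}
These are the frequency shifts of Longuet-Higgins and Phillips \cite{LP}.

\begin{lem}\label{lem:phase}
For fixed $j$ and $\tau$, uniformly for $|t-t_0|\le\tau\e^{-2}$,
$$
c_j(t)=c_j(t_0)\,e^{-\im(\Omega_j+\e^2(S_j-\beta_j))(t-t_0)}+o(\e).
$$
\end{lem}

\begin{proof}
By \eqref{cl} it is enough to prove this for $z_j$. Expand the equation for $z_j$ to third order, with remainder $O(\e^4)$. By \eqref{div}, its quadratic terms are removed by adding a unique quadratic polynomial to $z_j$. The new variable $\tilde z_j=z_j+O(\e^2)$ satisfies
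$$
\dot{\tilde z}_j=-\im\Omega_j\tilde z_j+\mathcal N_j(\tilde z)+O(\e^4),
$$
where $\mathcal N_j$ is a cubic series. By (H1), $\e^{-3}\mathcal N_j$ converges absolutely and uniformly.

Cubic changes of variables do not alter resonant monomials. So the resonant part of $\mathcal N_j$ is the one generated by \eqref{BNF}. By (H2) it equals $-\im\e^2(S_j-\beta_j)\tilde z_j+o(\e^3)$.

Each $e^{\im\Omega_lt}\tilde z_l$ has derivative $O(\e^3)$. Integrating by parts in time, any fixed nonresonant monomial contributes $O(\e^3)$ to Duhamel's formula. The tail of the series contributes an arbitrarily small multiple of $\e$.
\end{proof}

\section{Normal form and wave action}\label{sec:act}

We define the coordinates of Theorem \ref{thm:red} by
$$
h_k^\sigma:=\tfrac1{\sqrt2}\big(\Omega_k^{-1/2}f_k+\im\sigma\Omega_k^{1/2}g_k\big).
$$
Write $\bk=(k,\sigma)$, $\omega=\sigma\Omega_k$, and similarly $\bk'$, $\omega'$. System \eqref{sys} becomes
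\begin{equation}\label{hsys}
\dot h_\bk=-\im\omega h_\bk-\im\sum_{\bk'}\frac{\sigma'M_{\bk\bk'}}{2\sqrt{\Omega_k\Omega_{k'}}}h_{\bk'},
\end{equation}
where
$$
M_{\bk\bk'}:=(\cG-|D|)_{kk'}+(k\omega'+k'\omega)b_{k-k'}+\omega\omega'a_{k-k'}.
$$
Since $M$ is Hermitian, $\sum\sigma|h^\sigma_k|^2$ is conserved. This is Theorem \ref{thm:red}(i). As usual, we compute with regular solutions and extend by density.

Write \eqref{hsys} as $\dot h=(L_0+L_1+L_2)h$. Here $L_0=-\im\omega$, $L_1$ is the contribution of $\cG^{(1)}[\xi^{(1)}]$, and $L_2$ is the rest. For $|r|\le2$, the operator $L_2:\ell^2_r\to\ell^2_{r-1}$ has norm $O(\e^2)$.

The coefficient $\xi^{(1)}_l=c_l+\bar c_{-l}$ is a sum of two terms, to which we assign the wavenumber $l$ and the frequencies $\varpi=\Omega_l$ and $\varpi=-\Omega_l$ respectively. We denote by $L_1^\varpi$ and $\cG^{(1),\varpi}$ the corresponding parts of the matrix entries, and set
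\begin{equation}\label{F}
F_{\bk\bk'}:=\sum_{\varpi=\pm\Omega_{k-k'}}\frac{\im\,(L_1^\varpi)_{\bk\bk'}}{\omega-\omega'-\varpi}\quad\text{if }kk'<0,\qquad F_{\bk\bk'}:=0\quad\text{otherwise}.
\end{equation}

\begin{lem}[{\bf Normal form}]\label{lem:nf}
The operators $L_1,F:\ell^2_{-2}\to\ell^2_2$ have norm $O(\e)$. The variable $\tilde h:=(1+F)h$ solves
\begin{equation}\label{nf}
\dot{\tilde h}=(L_0+L_2+FL_1+R)\tilde h,\qquad\|R\|_{\ell^2_{-1}\to\ell^2_1}\le C\e^3.
\end{equation}
\end{lem}

\begin{proof}
The entries of $L_1$ vanish unless $kk'<0$, and then $|k-k'|=|k|+|k'|$. Put $d:=\min(1,|k|,|k'|)$. By \eqref{G12}, \eqref{cl} and \eqref{div},
\begin{equation}\label{Fbd}
|(L_1)_{\bk\bk'}|\le C\e\,d^{3/4}\langle|k|+|k'|\rangle^{-8},\qquad|F_{\bk\bk'}|\le C\e\,d^{1/4}\langle|k|+|k'|\rangle^{-8}.
\end{equation}
In particular the small divisors at $k=\mu$, of size $\sqrt\mu$, are harmless.

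By \eqref{F} and \eqref{cl}, the operator $Y:=\dot F+FL_0-L_0F+L_1$ has norm $O(\e^3)$ from $\ell^2_{-2}$ to $\ell^2_2$. Differentiating $\tilde h$ gives \eqref{nf} with
$$
R=\big(Y+FL_2-L_2F-FL_1F\big)(1+F)^{-1}.\qedhere
$$
\end{proof}

\begin{lem}[{\bf Wave action}]\label{lem:action}
Theorem \ref{thm:red}(ii) holds.
\end{lem}

\begin{proof}
Define functions $\mathsf x,\mathsf y$ by $\tilde h^\sigma_k=(\mathsf x_k+\im\sigma\mathsf y_k)/\sqrt2$, and let $\Lambda:=|D|^{1/2}$. Call an operator \emph{negligible} if it has norm $O(\e^2)$ from $H^{-1/4}$ to $H^{1/4}$. The operators $FL_1$, $R$ and the contribution of $\cG$ to $L_2$ are negligible. Up to negligible operators,
\begin{gather*}
\Lambda^{1/2}b\,\pa_\alpha\Lambda^{-1/2}=b\pa_\alpha+\tfrac14b_\alpha,\qquad
\Lambda^{-1/2}\pa_\alpha\, b\,\Lambda^{1/2}=b\pa_\alpha+\tfrac34b_\alpha,\\
\Lambda^{1/2}a\Lambda^{1/2}=a\Lambda.
\end{gather*}
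These relations, and the commutator bounds below, follow from Schur's test, uniformly in $\mu$. For instance, the first uses
$$
\big||k|^{1/4}k'|k'|^{-1/4}-k'-\tfrac14(k-k')\big|\le C\langle k-k'\rangle^3\langle k'\rangle^{-1},
$$
and the second follows from it by taking adjoints.

Set $r:=\sqrt{1+a}$ and $\mathcal D:=\pa_t+b\pa_\alpha+\frac12b_\alpha$. The spatial part of $\mathcal D$ is skew-adjoint. Up to negligible operators applied to $(\mathsf x,\mathsf y)$, equation \eqref{nf} reads
$$
\mathcal D\mathsf x=\Lambda\mathsf y-\tfrac14b_\alpha\mathsf x,\qquad\mathcal D\mathsf y=-r^2\Lambda\mathsf x+\tfrac14b_\alpha\mathsf y.
$$
Let $\vartheta:=(r_t+br_\alpha)/r-\frac12b_\alpha$. By Lemma \ref{lem:coef}, $\vartheta$ and $\vartheta_t$ are of size $\e^2$ in $H^9$. With $(\cdot,\cdot)$ the normalized $L^2$ product, define
$$
E':=(r\mathsf x,\mathsf x)+(r^{-1}\mathsf y,\mathsf y),\qquad E'':=\Re\big(\vartheta r^{-1}\langle D\rangle^{-1/2}\mathsf x,\mathsf y\big).
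$$
Write $\simeq$ for equality up to $O(\e^2\|\tilde h\|^2_{-1/4})$. In $\dot E'$ the terms containing $\Lambda$ add up to $2\Re([r,\Lambda]\mathsf y,\mathsf x)\simeq0$. Hence
$$
\dot E'\simeq(\vartheta r\mathsf x,\mathsf x)-(\vartheta r^{-1}\mathsf y,\mathsf y).
$$
The commutator $[\mathcal D,\vartheta r^{-1}\langle D\rangle^{-1/2}]$ is negligible. Therefore
\begin{align*}
\dot E''&\simeq\Re\big(\vartheta r^{-1}\langle D\rangle^{-1/2}\Lambda\mathsf y,\mathsf y\big)-\Re\big(\vartheta r^{-1}\langle D\rangle^{-1/2}\mathsf x,r^2\Lambda\mathsf x\big)\\
&\simeq(\vartheta r^{-1}\mathsf y,\mathsf y)-(\vartheta r\mathsf x,\mathsf x).
\end{align*}
So $E_t(h):=E'+E''$ satisfies $\dot E\simeq0$. By Lemma \ref{lem:nf}, $\|\tilde h\|_{-1/4}\le2\|h\|_{-1/4}$ and $E_t(h)=(1+O(\e))\|h\|^2$.
\end{proof}

\section{Resonant coefficients and the matrices $\tL_j$}\label{sec:res}

Up to terms of order $\e^3$, the entries of $L_2+FL_1$ are $-\im\sigma'\widetilde M_{\bk\bk'}/(2\sqrt{\Omega_k\Omega_{k'}})$, where
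\begin{equation}\label{Mt}
\begin{aligned}
\widetilde M_{\bk\bk'}:={}&\cG^{(1)}_{kk'}[\xi^{(2)}]+\cG^{(2)}_{kk'}[\xi^{(1)}]+(k\omega'+k'\omega)b^{(2)}_{k-k'}+\omega\omega'a^{(2)}_{k-k'}\\
&+\sum_{p,\varpi}\frac{\cG^{(1),\varpi}_{kp}[\xi^{(1)}]\ \cG^{(1)}_{pk'}[\xi^{(1)}]}{(\omega-\varpi)^2-|p|}.
\end{aligned}
\end{equation}
In the last term we summed over the sign $\sigma''$ of the intermediate mode, using
$$
\sum_{\sigma''=\pm}\frac{\sigma''}{2\Omega_p(s-\sigma''\Omega_p)}=\frac1{s^2-|p|}.
$$
Each entry is a series of quadratic monomials in $c_l,\bar c_l$ of total wavenumber $k-k'$.

By \eqref{hsys}, Lemma \ref{lem:G} and \eqref{Fbd}, the terms of $L_2+FL_1$ in which $k$, $k'$ or $p$ equals $\mu$ are $O(\e^2\mu^{1/4})$. We omit them. The other coefficients have limits as $\mu\to0$, obtained by setting $\mu=0$ in \eqref{Mt}. We call a monomial \emph{resonant} if its total frequency equals $\omega-\omega'$ at $\mu=0$.

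\begin{lem}\label{lem:res}
Let $j\ne0$, $\mathbf p:=(j,+)$ and $\mathbf q:=(-j,-)$. At $\mu=0$ the resonant parts of \eqref{Mt} are
\begin{gather*}
\widetilde M^{\rm res}_{\mathbf{pp}}=\widetilde M^{\rm res}_{\mathbf{qq}}=2\Omega_j\,j\sum_{l\neq0}\sgn(l)\,\Omega_l\min(|j|,|l|)\,|c_l|^2,\\
\widetilde M^{\rm res}_{\mathbf{pq}}=\overline{\widetilde M^{\rm res}_{\mathbf{qp}}}=|j|^3c_j^2.
\end{gather*}
\end{lem}

\begin{proof}
Changing the signs of $k,k',\sigma,\sigma'$ conjugates \eqref{Mt}, so it suffices to treat the row $\mathbf p$. The reflection $x\mapsto-x$ sends $k$ to $-k$ and $c_l$ to $-c_{-l}$, so we may assume $j>0$.

\smallskip
\noindent{\bf Computation of the diagonal entry.}
The resonant monomials are the $|c_l|^2$. Put $n:=|l|$ and $\varpi:=\sgn(l)\Omega_l$. By \eqref{wv} and \eqref{quad}, the coefficient of $|c_l|^2$ is $0$ in $a^{(2)}_0$ and $n\varpi$ in $b^{(2)}_0$. So the third term of \eqref{Mt} contributes $2j\Omega_jn\varpi$, while the first and fourth contribute nothing.

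The second and last terms need $p=j-n<0$. For $n>j$ they give
$$
2j^2(n-j)+\frac{4j^2(n-j)^2}{2\Omega_j(\Omega_j-\varpi)}=-2j\Omega_j(n-j)\varpi,
$$
because $n-j=(\varpi-\Omega_j)(\varpi+\Omega_j)$. The total is $2j\Omega_j\varpi\min(j,n)$.

\smallskip
\noindent{\bf Computation of the off-diagonal entry.}
A resonant monomial has total frequency $2\Omega_j$ and total wavenumber $2j$. Write the frequencies of its two factors as $\Omega_j(1\pm s)$ with $s\ge0$. The condition on wavenumbers is $\pm(1+s)^2\pm(1-s)^2=2$. Its solutions are $s=0$, with signs $(+,+)$, and $s=\frac12$, with signs $(+,-)$. So the resonant monomials are $c_j^2$ and, when $j=4n$, also $c_{9n}c_{-n}$.

The last term of \eqref{Mt} is absent, since $p$ cannot have sign opposite to both $j$ and $-j$.

The expressions \eqref{quad} pair only wavenumbers of opposite signs. Hence $c_j^2$ occurs only in $\cG^{(2)}$, and by \eqref{G12} its coefficient is $j^3$.

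The coefficients of $c_{9n}c_{-n}$ in $\xi^{(2)}_{8n}$, $b^{(2)}_{8n}$ and $a^{(2)}_{8n}$ are $\im n$, $3n^{3/2}$ and $-12n^2$. In the sum in \eqref{G12} only $p=-5n$ contributes. The first four terms of \eqref{Mt} thus give
\begin{equation}\label{cancel}
n^3\big(32+(128-160)-48+48\big)=0.\qedhere
\end{equation}
\end{proof}

The resonance in \eqref{cancel} is the one between the wavenumbers $\frac14$ and $\frac94$ in \cite{BMV}. There, the same cancellation makes the first isola degenerate. Here it ensures that the off-diagonal entry of the $j$-th block involves only $c_j$.

\begin{proof}[Proof of Theorem \ref{thm:red}(iii)]
Let $\|h(t_0)\|=1$ and $|t-t_0|\le\tau\e^{-2}$. All estimates below are uniform in $h(t_0)$, $t_0$ and $t$. By \eqref{rough}, which uses only (ii), $\|h(t)\|\le C$. By Lemma \ref{lem:nf}, $\tilde h=h+O(\e)$.

We label $k$ by the integer $k-\mu$. For each fixed index, \eqref{nf} shows that $H_\bk:=e^{\im\omega t}\tilde h_\bk$ has derivative $O(\e^2)$. For $k=\mu$ the derivative is $o(\e^2)$, so these two components are constant up to $o(1)$. By \eqref{cl}, each $\e^{-1}e^{\im\Omega_lt}c_l$ also has derivative $O(\e^2)$.

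\smallskip
\noindent{\bf Averaging.}
For fixed $\bk$ with $k\neq\mu$, equations \eqref{nf} and \eqref{Mt} express $\dot H_\bk$, up to $o(\e^2)$, as a series of terms
$$
\e^2e^{\im\theta t}B(t)H_{\bk'}(t),\qquad\theta:=\omega-\omega'-\varpi_1-\varpi_2,\qquad k'\ne\mu.
$$
Here $\varpi_1,\varpi_2$ are the frequencies of a monomial, and $\dot B=O(\e^2)$. By \eqref{cl}, the coefficients $B$ are dominated by a summable sequence independent of $\e$ and $t$. We may therefore pass to the limit term by term.

After an integration by parts, the time integral of a term is $O(\e^2/|\theta|)$. This tends to zero for a nonresonant monomial.

Suppose the monomial is resonant, but $\bk,\bk'$ belong to different blocks $j\ne j'$. Both frequencies of the $j$-th block have the form $\pm\Omega_j+\mu\Omega_j'+O(\mu^2)$. Hence
$$
\theta=\mu(\Omega'_j-\Omega'_{j'})+O(\mu^2).
$$
Since $j\mapsto\Omega'_j$ is injective, $|\theta|\ge c\e$, and the integral is $O(\e)$.

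Only the terms of Lemma \ref{lem:res} remain. Put $P:=\tilde h^+_{j+\mu}$ and $Q:=\tilde h^-_{-j+\mu}$. Using (H2), we find that $(P,Q)$ satisfies, up to $o(1)$, the Duhamel formula for
\begin{equation}\label{PQ}
\begin{aligned}
\dot P&=-\im(\Omega_{j+\mu}+\e^2S_j)P+\tfrac\im2|j|^{5/2}c_j^2\,Q,\\
\dot Q&=\im(\Omega_{j-\mu}+\e^2S_j)Q-\tfrac\im2|j|^{5/2}\bar c_j^{\,2}P.
\end{aligned}
\end{equation}

\noindent{\bf Removal of the phases.}
Let $\phi_j(t):=\arg c_j(t)$ if $\rho_j>0$, and $\phi_j(t):=-(\Omega_j+\e^2S_j)t$ if $\rho_j=0$. In both cases $c_j=\e\rho_je^{\im\phi_j}+o(\e)$. By Lemma \ref{lem:phase}, on our time interval $\phi_j$ agrees modulo $2\pi$, up to $o(1)$, with an affine function of slope $-\Omega_j-\e^2(S_j-\beta_j)$.

We define $\Theta(t)$ on the $j$-th block, $|j|\le N$, as the map $(\mathsf p,\mathsf q)\mapsto(P,Q)$ given by
$$
P=e^{\im\phi_j-\im\mu\Omega_j't}\,\mathsf p,\qquad Q=-\im e^{-\im\phi_j-\im\mu\Omega'_jt}\,\mathsf q.
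$$
On $h^\sigma_\mu$ we let $\Theta(t):=e^{-\im\sigma\Omega_\mu t}$, and on the remaining modes $\Theta(t):=1$.

Replace $\phi_j$ by its affine approximation, at the cost of another error $o(1)$. Since
$$
\Omega_{j\pm\mu}=\Omega_j\pm\mu\Omega'_j-\e^2\kappa_j+o(\e^2),
$$
the shifts $S_j$ cancel, and \eqref{PQ} becomes
$$
\frac d{dt}\begin{pmatrix}\mathsf p\\ \mathsf q\end{pmatrix}=\e^2\big(\tL_j+o(1)\big)\begin{pmatrix}\mathsf p\\ \mathsf q\end{pmatrix}.
$$
Gronwall's lemma, applied to the finitely many blocks with $|j|\le N$, gives (iii). This completes the proof of Theorem \ref{thm:red}.
\end{proof}

\end{document}
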